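\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Sobolev flows along fractional Brownian paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
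The DiPerna--Lions theory of flows is extended to the noise coefficients of
equations driven by a fractional Brownian motion of index $H\in(1/4,1)$.
Bounded divergence-free vector fields generate a unique, stable,
measure-preserving flow if they lie in $W^{1,1/H}$, for $H>1/2$, or in
$W^{\alpha,2}$ with $\alpha>1/(2H)$, for $H\le1/2$. Stability fails in
$W^{\alpha,q}$ whenever $\alpha q<1/H$. The flow is characterized without
iterated integrals, by means of a sewing lemma for increments that are odd
under time reversal.
\end{abstract}

\section{Introduction}

Lyons' theory of rough paths~\cite{Lyo98} solves the equation
\begin{equation}\label{eq:main}
dY_t=\sum_{a=1}^m\sigma_a(Y_t)\,dB^a_t
\end{equation}
for a $\gamma$-H\"older path $B$, once enough iterated integrals of $B$ are
supplied. Gubinelli based the theory on one analytic tool, the sewing map
$\Lambda$~\cite{Gub04}, and then extended it to non-geometric integrals of any
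roughness by indexing them with rooted trees~\cite{Gub10}. The sewing map acts
on increments of order larger than one. This fixes the number of trees which
are needed, and it also fixes the regularity of the vector fields at about
$1/\gamma$ bounded derivatives. Davie~\cite{Dav08} showed that this cannot be
lowered if the fields are allowed to depend on the path.

For ordinary differential equations a much larger class is available. By the
work of DiPerna and Lions~\cite{DL89} and of Ambrosio~\cite{Amb04}, a
divergence-free field with one integrable derivative has a unique
measure-preserving flow. Crippa and De~Lellis~\cite{CD08} found a quantitative
form of the result. When $B$ is a Brownian motion, It\^o calculus gives
analogous statements for Sobolev diffusion
coefficients~\cite{LL08,Zha10,FLT10}.

Outside the semimartingale setting, low Sobolev regularity has been reached for
the drift. The unbounded rough drivers of Bailleul and Gubinelli~\cite{BG17}
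treat the transport equation as an infinite-dimensional rough equation, in the
spirit of the last section of~\cite{Gub10}. In that framework
Galeati--Leahy--Nilssen~\cite{GLN25} and Nilssen--Vean~\cite{NV26} allow a
DiPerna--Lions drift, but they ask for more than $1/\gamma$ bounded derivatives
of the $\sigma_a$. For a fractional Brownian motion of index $H>1/3$, Matsuda
and Mayorcas~\cite{MM} use stochastic sewing~\cite{Le20} to prove pathwise
uniqueness from every starting point, when $\sigma$ is uniformly elliptic and
H\"older of order larger than $\max\{1/(2H),(1-H)/H\}$. Some $BV$ coefficients
with a special structure are covered by~\cite{HTV}.

Our purpose is to obtain a DiPerna--Lions theory for the fields $\sigma_a$
themselves, when $B$ is a fractional Brownian motion. We treat the whole range
$H>1/4$ in which $B$ has a canonical lift~\cite{CQ02}. We show that bounded
divergence-free fields on a torus generate a unique and stable flow provided
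that
\[
\sigma\in W^{1,1/H}\quad(H>1/2),\qquad\qquad
\sigma\in W^{\alpha,2},\ \ \alpha>\frac1{2H}\quad(H\le1/2),
\]
and that stability is lost in $W^{\alpha,q}$ as soon as $\alpha q<1/H$. The
fields may be degenerate and discontinuous. For $H\le1/2$ we use half as many
derivatives as rough path theory, and they need only be square integrable.

At this regularity the elementary differentials of higher order no longer make
sense, so solutions cannot be described by an expansion over trees. We keep
only the first term of the expansion and replace all the others by two
symmetries, conservation of volume and time reversal. These lower the exponent
in the sewing lemma from $1$ to $1/2$. They apply only to stationary processes,
while two trajectories starting at distance $\eps$ are far from stationary.
The price of this is measured by an entropy of order $|\log\eps|$, and we show
that the logarithm of the distance grows by a power of this entropy which is
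smaller than one. This gives uniqueness.

Several ingredients are borrowed. The Markovian representation of $B$ is a
variant of that of Carmona and Coutin~\cite{CC98}. Forward and backward
martingales come from Lyons and Zheng~\cite{LZ88} and are close to the estimate
of Kipnis and Varadhan~\cite{KV86}; see~\cite{NPSS06} for the discrete form
and~\cite{DOP21} for a use in rough path theory. Entropy production is used in
a similar way in~\cite{GPV88,Pey08}. The logarithmic functional is that
of~\cite{CD08}. The counterexample follows an idea of Depauw~\cite{Dep03} and
uses the mixing flows of Alberti, Crippa and Mazzucato~\cite{ACM19}.

\bigskip
The paper is organized as follows. In Sect.~\ref{sec:flows} we define flows and
state the results. Sect.~\ref{sec:rev} describes the behavior of the noise
under time reversal, and Sect.~\ref{sec:sew} proves the sewing estimates. They
are applied to a single trajectory in Sect.~\ref{sec:one} and to a pair of
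trajectories in Sect.~\ref{sec:two}, where the main theorem is proved.
Sect.~\ref{sec:counter} contains the counterexample. An inequality on Sobolev
functions is left to App.~\ref{app}.

\section{Flows}\label{sec:flows}

Let $\TT=\RR^d/\mathbb Z^d$ and let $|x|$ be the distance from $x\in\TT$ to
$0$. Let $B$ be a fractional Brownian motion of index $H\in(1/4,1)$ with $m$
independent components. We write $\sigma(x)b=\sum_a\sigma_a(x)b^a$ for
$b\in\RR^m$. Increments are denoted as in~\cite{Gub10}:
\[
\delta g_{ts}=g_t-g_s,\qquad \delta A_{tus}=A_{ts}-A_{tu}-A_{us},\qquad
B_{ts}=B_t-B_s .
\]
Throughout the paper
\[
r=1\quad\text{if }H>1/2,\qquad\qquad r=2\quad\text{if }H\le1/2,
\]
so that $H\le1/r<2H$.

\begin{definition}\label{def:flow}
Let $Y^h:\TT\times C([0,h];\RR^m)\to\TT$, $h>0$, be Borel maps. For $s<t$ and
$h=t-s$ put
\[
Y_{ts}(x)=Y^h\big(x,(B_{s+u}-B_s)_{u\le h}\big),\qquad
Y_{st}(x)=Y^h\big(x,(B_{t-u}-B_t)_{u\le h}\big).
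\]
We call $Y$ a \emph{flow} if for every choice of $s<u<t$, almost surely,
\begin{enumerate}
\item[(i)] $Y_{ts}$ preserves Lebesgue measure;
\item[(ii)] $Y_{ts}=Y_{tu}\circ Y_{us}$ almost everywhere;
\item[(iii)] $Y_{st}\circ Y_{ts}=\mathrm{id}$ almost everywhere.
\end{enumerate}
The flow \emph{solves} eq.~\eqref{eq:main} if moreover
\begin{enumerate}
\item[(iv)] $\displaystyle\EE\int_\TT\big|Y_{h0}(x)-x-\sigma(x)B_{h0}\big|^r\,dx=o(h)$
as $h\to0$.
\end{enumerate}
\end{definition}

The reversed path $(B_{t-u}-B_t)_u$ is again a fractional Brownian motion.
Hence (i)--(iii) hold also for the backward maps, and (ii) holds for times in
any order.

\begin{example}\label{ex:smooth}
Let $\sigma$ be smooth and divergence free. The \emph{classical flow} is the
solution of eq.~\eqref{eq:main} driven by the canonical lift $\mathbf B$ of
$B$. It is the limit of the flows driven by the piecewise linear interpolations
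of $B$~\cite{CQ02,FV10}, and so it satisfies (i)--(iii). For every $\gamma<H$
close to $H$, the integrand in (iv) is bounded by
$C(\|\mathbf B\|_\gamma^2h^{2\gamma})^r$, where the homogeneous H\"older norm
$\|\mathbf B\|_\gamma$ has all moments~\cite{FV10}. Since $2Hr>1$, (iv) holds.
Other branched lifts of $B$ give other solutions of eq.~\eqref{eq:main}. For
instance, when $H=1/2$ the It\^o solution satisfies (ii) and (iv), but in
general not (iii).
\end{example}

Let $\cV$ be the space of families $\sigma$ of divergence-free fields in
\[
L^\infty\cap W^{1,1/H}\quad\text{if }H>1/2,\qquad\qquad
L^\infty\cap W^{\alpha,2}\quad\text{if }H\le1/2,
\]
where $\alpha>1/(2H)$ is fixed.

\begin{theorem}\label{th:main}
For every $\sigma\in\cV$ there is a flow solving eq.~\eqref{eq:main}, and it is
unique up to null sets. The process $t\mapsto Y_{t0}$, defined on
$\TT\times\Omega$, has a continuous modification. If $Y,Y'$ are the flows of
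$\sigma,\sigma'$ and $\|\sigma\|_\cV,\|\sigma'\|_\cV\le K$, then for $t\le T$
\begin{equation}\label{eq:stab}
\EE\int_\TT|Y_{t0}(x)-Y'_{t0}(x)|\,dx\le
C\Big[\log\Big(2+\frac1{\|\sigma-\sigma'\|_{L^1}}\Big)\Big]^{-\beta}.
\end{equation}
Here $\beta=H$ if $H>1/2$, while $\beta$ is any number in $(0,H)$ if $H\le1/2$.
The constant $C$ depends only on $d,m,H,\alpha,\beta,K,T$.
\end{theorem}

\begin{corollary}\label{cor:transport}
Let $\sigma^n$ be smooth, bounded in $\cV$ and convergent to $\sigma$ in $L^1$.
Let $u_0\in L^2(\TT)$. For each $t$, the solutions $u^n_t=u_0\circ Y^n_{0t}$ of
the transport equations $du+\sum_a\sigma^n_a\cdot\nabla u\,dB^a=0$ converge to
$u_0\circ Y_{0t}$ strongly in $L^2(\TT\times\Omega)$. In particular the limit
does not depend on the approximation and conserves the $L^2$ norm.
\end{corollary}

\begin{theorem}\label{th:sharp}
Let $\alpha\ge0$ and $q\ge1$ satisfy $\alpha q<1/H$, and let
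$d=m=\lfloor1/H\rfloor+3$. There are two sequences $\sigma^n,\tilde\sigma^n$ of
smooth divergence-free fields, bounded in $L^\infty$ and convergent in
$W^{\alpha,q}$ to the same limit, whose classical flows satisfy
\[
\liminf_{n\to\infty}\ \EE\int_\TT|Y^n_{10}(x)-\tilde Y^n_{10}(x)|\,dx>0 .
\]
\end{theorem}

\begin{remark}
Let $1\le q\le\min\{2,1/H\}$. By interpolation, bounded divergence-free fields
in $W^{\alpha,q}$ with $\alpha q>1/H$ belong to a space $\cV$. For these $q$ the
threshold for stability is therefore exactly $\alpha q=1/H$. As $H\to1$ the
space $W^{1,1/H}$ becomes the space $W^{1,1}$ of~\cite{DL89}.
\end{remark}

\begin{remark}
As in~\cite{DL89}, uniqueness refers to flows and not to single trajectories.
We do not treat drifts, compressible fields, or the endpoint $\alpha=1/(2H)$
for $H\le1/2$. The result is probabilistic and says nothing about a prescribed
rough path.
\end{remark}

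Until the end of Sect.~\ref{sec:two} we fix two more exponents. If $H>1/2$ we
take $q=1/H$ and $\gamma\in(1/2,H)$. If $H\le1/2$ we may assume $1<\alpha<2$,
and we take $\gamma$ and $q$ with
\begin{equation}\label{eq:exps}
1/H<1/\gamma<q<2\alpha<4 .
\end{equation}
In both cases $r\le q$ and $\gamma<1/r<2\gamma$. We shall prove
eq.~\eqref{eq:stab} with $\beta=1/q$, which is enough because $q$ can be taken
arbitrarily close to $1/H$. The symbol $\lesssim$ hides constants depending on
these exponents and on $d,m,K$.

If $\|\sigma\|_\cV,\|\sigma'\|_\cV\le K$ then $\|\sigma\|_{W^{1,q}}\lesssim1$,
and for some $\theta>0$ the difference $e=\sigma-\sigma'$ satisfies
\begin{equation}\label{eq:interp}
\|e\|_{L^q}\lesssim\|e\|_{L^1}^\theta\quad(H>1/2),\qquad\qquad
\|e\|_{W^{1,q}}\lesssim\|e\|_{L^1}^\theta\quad(H\le1/2).
\end{equation}
Indeed, for $H\le1/2$, interpolation with $L^\infty$ bounds the $L^q$ norm of
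the $j$-th Littlewood--Paley block of $e$ by a multiple of
$\min\{2^{-2\alpha j/q},\|e\|_{L^1}^{1/q}\}$, and $2\alpha/q>1$. The other
statements are proved in the same way.

We denote by $M$ the maximal operator, which is bounded on $L^p$ for $p>1$. We
often use the inequality (see~\cite{Haj96})
\begin{equation}\label{eq:haj}
|f(x)-f(y)|\lesssim|x-y|\,\big(M|\nabla f|(x)+M|\nabla f|(y)\big),
\end{equation}
valid at all Lebesgue points of $f\in W^{1,1}$. Finally
$\iota(x)=(e^{2\pi ix_j}-1)_{j\le d}$ is a smooth embedding of $\TT$ in
$\RR^{2d}$, with $\iota(0)=0$ and $|\iota(x)-\iota(y)|\asymp|x-y|$.

\section{Time reversal}\label{sec:rev}

Let $\mu$ be the measure on $(0,\infty)$ with density $c_H\lambda^{1-2H}$ if
$H>1/2$ and $c_H\lambda^{-1-2H}$ if $H<1/2$. Let $\eta_t(\psi)$, for $t\in\RR$
and $\psi\in L^2(\mu)$, be a centered Gaussian family with $m$ independent
components, each with covariance
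\[
\EE\,\eta^a_t(\psi)\,\eta^a_s(\chi)=\int e^{-\lambda|t-s|}\,\psi\chi\,d\mu .
\]
The process $\eta$ is stationary and has the same law as $(\eta_{-t})_t$. It is
Markov, because $\eta_t(\psi)-\eta_s(e^{-\lambda(t-s)}\psi)$ is independent of
$(\eta_u)_{u\le s}$ for $s<t$. For a suitable $c_H$ we can realize $B$ as
\begin{align*}
B_{ts}&=\sum_{k\in\mathbb Z}(\eta_t-\eta_s)(\one_{(2^{k-1},2^k]})&&(H<1/2),\\
B_{ts}&=\sum_{k\ge0}B^k_{ts},\qquad
B^k_{ts}=\int_s^t\eta_u(\one_{\Lambda_k})\,du&&(H>1/2),
\end{align*}
where $\Lambda_0=(0,1]$ and $\Lambda_k=(2^{k-1},2^k]$ for $k\ge1$. This follows
from the identities
$\int(1-e^{-\lambda h})\lambda^{-1-2H}d\lambda=c\,h^{2H}$ for $H<1/2$ and
$\int e^{-\lambda h}\lambda^{1-2H}d\lambda=c\,h^{2H-2}$ for $H>1/2$. When
$H=1/2$ we let $\eta$ be constant. By the \emph{noise} we mean $\eta$ together
with the increments of $B$.

Consider a flow $Y$ on a torus of any dimension. Under $\PP$, let $Z_0$ be
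uniform and independent of the noise, and put $Z_t=Y_{t0}(Z_0)$. By (i)--(iii),
\begin{equation}\label{eq:stat}
\text{$Z_t$ is uniform and independent of the noise, and $Z_u=Y_{ut}(Z_t)$ a.s.,}
\end{equation}
for all $t,u\ge0$. Let $X_t=(Z_t,\eta_t)$. The \emph{block} over $I=[s,t]$ and
the \emph{reversed block} are
\[
(X_{s+u},\,B_{s+u}-B_s)_{0\le u\le t-s}\qquad\text{and}\qquad
(X_{t-u},\,B_{t-u}-B_t)_{0\le u\le t-s}.
\]

\begin{lemma}\label{lem:markov}
The law of a block depends only on its length. If $H\le1/2$, a block has the
same law as its reversal, and the blocks before and after time $t$ are
conditionally independent given $X_t$.
\end{lemma}

\begin{proof}
By eq.~\eqref{eq:stat} the block over $[s,t]$ is a fixed function of $Z_s$ and
of the noise on $[s,t]$, which are independent. If $H<1/2$, replacing
$\eta_{s+u}$ by $\eta_{t-u}$ replaces $B_{s+u}-B_s$ by $B_{t-u}-B_t$. So the
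reversed block is the same function of $Z_t$ and of the reversed noise. The
blocks before (after) $t$ are functions of $Z_t$ and of the noise before
(after) $t$, and the last claim follows from the Markov property of $\eta$. For
$H=1/2$ use the symmetry and independence of the increments of $B$.
\end{proof}

When $H>1/2$ the process $X$ is not reversible, and we use a splitting of the
noise instead.

\begin{lemma}\label{lem:split}
Let $H>1/2$ and $s<t$. Then $\EE|B^k_{ts}|\lesssim2^{k(1-H)}(t-s)$ for $k\ge0$.
For $k\ge1$ we have $B^k_{ts}=W^k_{ts}+\widehat W^k_{ts}$, where both terms are
functions of the noise on $[s,t]$ and are centered Gaussian with covariance
$v_k(t-s)\mathrm{Id}$, $v_k\lesssim2^{k(1-2H)}$. The $W^k_{ts}$, $k\ge1$, are
independent of each other and of $(\eta_u)_{u\le s}$. The $\widehat W^k_{ts}$
are independent of each other and of $(\eta_u)_{u\ge t}$.
\end{lemma}

\begin{proof}
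The first bound holds because $\mu(\Lambda_k)\lesssim2^{k(2-2H)}$. Put
$\zeta_t=\eta_t(\lambda^{-1}\one_{\Lambda_k})$ and
\[
W^k=\tfrac12(B^k+\delta\zeta),\qquad\widehat W^k=\tfrac12(B^k-\delta\zeta).
\]
For $v\le s$ the covariance of $W^k_{ts}$ with $\eta_v(\psi)$ vanishes, since
\[
\int_s^te^{-\lambda(u-v)}du
+\lambda^{-1}\big(e^{-\lambda(t-v)}-e^{-\lambda(s-v)}\big)=0 .
\]
Reversing $\eta$ on $[s,t]$ exchanges $W^k_{ts}$ and $\widehat W^k_{ts}$. A
direct computation gives $v_k=\frac12\int_{\Lambda_k}\lambda^{-1}d\mu$.
Independence in $k$ holds because the sets $\Lambda_k$ are disjoint.
\end{proof}

\section{Sewing of odd increments}\label{sec:sew}

If $a$ is a function of blocks, we write $a_I$ for its value on the block over
$I$ and $\check a_I$ for its value on the reversed block. We call $a$
\emph{odd} if $\check a=-a$. An increment $R$ is \emph{local} if
$R_{ts}=R_{[s,t]}$ is such a function, with values in a Euclidean space. We
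then put $\delta R_{[s,t]}=\delta R_{tus}$ with $u=(s+t)/2$. If $R$ is odd, so
is $\delta R$.

Let $\cD_k(I)$ be the partition of $I$ into $2^k$ equal intervals and let
$\cD_k=\cD_k([0,1])$. For every $n$,
\begin{equation}\label{eq:dyadic}
R_I=\sum_{J\in\cD_n(I)}R_J+\sum_{k<n}\ \sum_{J\in\cD_k(I)}\delta R_J .
\end{equation}
In this section $R$ is a local increment with all moments finite, such that
\begin{equation}\label{eq:small}
\|R_{h0}\|_{L^r(\PP)}=o(h^{1/r})\qquad\text{as }h\to0 .
\end{equation}
When $H\le1/2$ we also assume that $R$ is odd.

\begin{proposition}[Stationary sewing]\label{prop:sew}
For $r\le p<\infty$,
\[
\|R_{h0}\|_{L^p(\PP)}\le
C_p\sum_{k\ge0}2^{k/r}\,\|\delta R_{[0,2^{-k}h]}\|_{L^p(\PP)} .
\]
\end{proposition}

\begin{proof}
For $r=1$ apply the triangle inequality to eq.~\eqref{eq:dyadic}. The first sum
there tends to zero in $L^1$.

Let $r=2$. Divide $I$ into $n$ equal intervals $I_i=[t_i,t_{i+1}]$, $0\le i<n$,
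and let $a$ be an odd function of blocks of that length. By
Lemma~\ref{lem:markov}, $\EE[a_{I_i}|X_{t_i}]=\bar a(X_{t_i})$ for a function
$\bar a$ which does not depend on $i$. Define
\[
N_I[a]=a_{I_0}+\sum_{i=1}^{n-1}\big(a_{I_i}-\bar a(X_{t_i})\big).
\]
Reversal of $I$ changes the sign of $\sum_ia_{I_i}$ and leaves
$\sum_{i=1}^{n-1}\bar a(X_{t_i})$ unchanged. Hence
\begin{equation}\label{eq:LZ}
\sum_ia_{I_i}=\tfrac12\big(N_I[a]-\check N_I[a]\big).
\end{equation}
The terms of $N_I[a]$ with $i\ge1$ are martingale differences, and
$\check N_I[a]$ has the same law as $N_I[a]$. Burkholder's inequality gives
$\|\sum_ia_{I_i}\|_{L^p}\le C_p\sqrt n\,\|a_{I_0}\|_{L^p}$. Apply this to each
inner sum in eq.~\eqref{eq:dyadic}. The first sum tends to zero in $L^2$ by
eq.~\eqref{eq:small}, and Fatou's lemma concludes.
\end{proof}

The next result allows an arbitrary bounded initial density. It is essential
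that its right-hand sides are computed under the new law.

\begin{proposition}[Sewing with entropy]\label{prop:ent}
Let $H\le1/2$ and let $d\QQ=\rho(Z_0)\,d\PP$ be a probability with
$\rho\le e^S$. Put $\Gamma_k=\sum_{J\in\cD_k}\EE_\QQ|\delta R_J|^2$. Then
\begin{align}
|\EE_\QQ R_{10}|&\le(1+\sqrt{2S})\sum_{k\ge0}\Gamma_k^{1/2},\label{eq:ent1}\\
\sum_{I\in\cD_n}\EE_\QQ\min\{1,|R_I|^2\}&\le
1+2S+3\Big(\sum_{k\ge n}\Gamma_k^{1/2}\Big)^2\qquad(n\ge0).\label{eq:ent2}
\end{align}
\end{proposition}

\begin{proof}
Let $L_t$ be the conditional expectation of $\rho(Z_0)$ given all the blocks
after time $t$. It is a reverse martingale, and $L_t=\rho_t(X_t)$ for some
function $\rho_t$ by the Markov property. For $I=[s,t]$ put
$e_I=\EE(\sqrt{L_s}-\sqrt{L_t})^2$. The inequality
$(\sqrt x-\sqrt y)^2\le x\log(x/y)-x+y$ gives
\[
e_I\le\EE[L_s\log L_s]-\EE[L_t\log L_t],\qquad\text{hence}\qquad
\sum_{I\in\cD_k}e_I\le S .
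\]
Let $I^+=[t,2t-s]$ be the next interval. For any function $a$ of blocks,
stationarity and then reversibility give
\begin{equation}\label{eq:swap}
\EE_\QQ a_I=\EE[L_sa_I],\qquad
\EE_\QQ a_{I^+}=\EE[\rho_t(X_s)a_I]=\EE[L_t\check a_I].
\end{equation}

If $a$ is odd, eq.~\eqref{eq:swap} and the Cauchy--Schwarz inequality yield
\[
|\EE_\QQ(a_I+a_{I^+})|=|\EE[(L_s-L_t)a_I]|\le
\sqrt{2e_I}\,\big(\EE_\QQ|a_I|^2+\EE_\QQ|a_{I^+}|^2\big)^{1/2}.
\]
Group the intervals of $\cD_k$, $k\ge1$, in consecutive pairs. We get
\[
\Big|\sum_{J\in\cD_k}\EE_\QQ a_J\Big|\le
\sqrt{2S}\,\Big(\sum_{J\in\cD_k}\EE_\QQ|a_J|^2\Big)^{1/2}.
\]
Apply this to the terms of eq.~\eqref{eq:dyadic}, and bound the term $k=0$ by
$\Gamma_0^{1/2}$. Since $\QQ\le e^S\PP$, eq.~\eqref{eq:small} gives
\begin{equation}\label{eq:finest}
\sum_{J\in\cD_k}\EE_\QQ|R_J|^2\to0\qquad\text{as }k\to\infty,
\end{equation}
and eq.~\eqref{eq:ent1} follows.

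Now let $I\in\cD_n$ and $n'>n$. Expand $R_I$ by eq.~\eqref{eq:dyadic} down to
intervals of length $2^{-n'}$ and apply eq.~\eqref{eq:LZ} at each level. This
gives $R_I=\frac12(N_I-\check N_I)$, where $N_I$ is a sum of terms $N_I[a]$,
one for each level. The density of $\QQ$ depends only on $Z_0$, so the
martingale property persists under $\QQ$, and
$\EE_\QQ|N_I[a]|^2\le\sum_i\EE_\QQ|a_{I_i}|^2$. By Minkowski's inequality and
eq.~\eqref{eq:finest},
\[
\Big(\sum_{I\in\cD_n}\EE_\QQ|N_I|^2\Big)^{1/2}\le
\sum_{k\ge n}\Gamma_k^{1/2}+o(1)\qquad\text{as }n'\to\infty .
\]
Let $w=\min\{1,|N|^2\}$, so that $\min\{1,|R_I|^2\}\le w_I+\check w_I$. From
$L_s\le2L_t+2(\sqrt{L_s}-\sqrt{L_t})^2$ and eq.~\eqref{eq:swap} we obtain
\[
\EE_\QQ\check w_I=\EE[L_s\check w_I]\le2\,\EE_\QQ w_{I^+}+2e_I .
\]
Use this for all $I\in\cD_n$ except the last one, where $\check w_I\le1$. Sum
over $I$ and let $n'\to\infty$.
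\end{proof}

\section{One trajectory}\label{sec:one}

Let $Y$ be a flow solving eq.~\eqref{eq:main} for a bounded $\sigma$, and put
$\Delta_{ts}=|Z_t-Z_s-\sigma(Z_s)B_{ts}|$. For a smooth $\varphi$ let
$f=\nabla\varphi\,\sigma$ and define
\begin{equation}\label{eq:Rphi}
R^\varphi_{ts}=\delta\varphi(Z)_{ts}-A_{ts},\qquad
A_{ts}=\tfrac12\big(f(Z_s)+f(Z_t)\big)B_{ts}.
\end{equation}
This increment is local and odd, and
\begin{equation}\label{eq:deltaR}
\delta R^\varphi_{tus}=
\tfrac12\big(\delta f(Z)_{us}\,B_{tu}-\delta f(Z)_{tu}\,B_{us}\big).
\end{equation}

\begin{lemma}\label{lem:chain}
Both $P_{ts}=\delta\varphi(Z)_{ts}-f(Z_s)B_{ts}$ and $R^\varphi_{ts}$ satisfy
eq.~\eqref{eq:small}.
\end{lemma}

\begin{proof}
Taylor's formula gives $|P_{ts}|\le C(\Delta_{ts}+|B_{ts}|^2)$. The claim for
$P$ follows from (iv) and $2H>1/r$. By eq.~\eqref{eq:stat}, $P_{st}$ has the
same law as $P_{ts}$, and $R^\varphi_{ts}=\frac12(P_{ts}-P_{st})$.
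\end{proof}

Condition (iv) is only qualitative. We now show that it improves to a uniform
estimate.

\begin{lemma}\label{lem:one}
Let $\|\sigma\|_\cV\le K$. For $h\le1$, with norms taken under $\PP$,
\[
\PP(|\delta Z_{h0}|>h^\gamma)\lesssim h^{\gamma q},\qquad
\|\delta Z_{h0}\|_{L^q}+\|\delta\sigma(Z)_{h0}\|_{L^q}\lesssim h^\gamma,\qquad
\|\Delta_{h0}\|_{L^q}\lesssim h^{2\gamma}.
\]
\end{lemma}

\begin{proof}
Let $\pi(h)=\PP(|\delta Z_{h0}|>h^\gamma)$, take $\varphi=\iota$ in
eq.~\eqref{eq:Rphi}, and fix $\gamma'\in(\gamma,H)$. The functions $f$ and
$\sigma$ are bounded in $L^\infty\cap W^{1,q}$, and $Z_0,Z_h$ are uniform. So
eq.~\eqref{eq:haj} gives, for $r\le p\le q$,
\begin{equation}\label{eq:df}
\|\delta f(Z)_{h0}\|_{L^p}+\|\delta\sigma(Z)_{h0}\|_{L^p}\lesssim
h^\gamma+\pi(h)^{1/p}.
\end{equation}
An increment of $B$ over a time $h$ exceeds $h^{\gamma'}$ with probability
smaller than any power of $h$. By eq.~\eqref{eq:deltaR},
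\[
\|\delta R^\iota_{[0,2h]}\|_{L^p}\lesssim
h^{\gamma'}\big(h^\gamma+\pi(h)^{1/p}\big).
\]

Suppose that for some $\theta\in[1-r\gamma,\gamma q]$ and $\kappa\ge1$ we have
\begin{equation}\label{eq:hyp}
\pi(h)\le\kappa h^\theta\qquad\text{for all }h\le1 .
\end{equation}
Choose $p=\max\{r,\theta/\gamma\}\in[r,q]$. Then
$1/r-\gamma\le\theta/p\le\gamma$, and so $\gamma'+\theta/p>1/r$.
Proposition~\ref{prop:sew} gives
\begin{equation}\label{eq:Rp}
\|R^\iota_{h0}\|_{L^p}\lesssim\kappa^{1/p}h^{\gamma'+\theta/p}.
\end{equation}
Since $|\delta Z|\lesssim|B|+|R^\iota|$, Markov's inequality yields
\begin{equation}\label{eq:gain}
\pi(h)\le C\kappa\,h^{\theta+\gamma'-\gamma},
\end{equation}
where $C\ge1$ depends neither on $\kappa$ nor on the flow.

By (iv), eq.~\eqref{eq:hyp} holds for $\theta=1-r\gamma$ and some finite
$\kappa$. Take the least such $\kappa\ge1$ and define $h_0$ by
$Ch_0^{\gamma'-\gamma}=1/2$. Using eq.~\eqref{eq:gain} for $h\le h_0$ and
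$\pi\le1$ for $h>h_0$, we find $\kappa\le\max\{\kappa/2,h_0^{-\theta}\}$. Thus
$\kappa\lesssim1$. Finitely many applications of eq.~\eqref{eq:gain} now lead
to $\theta=\gamma q$, which is the first claim. The second follows from the
first and from eq.~\eqref{eq:df}. For the third use
$\Delta\lesssim|R^\iota|+|\delta f(Z)|\,|B|+|B|^2$ and eq.~\eqref{eq:Rp} with
$p=q$.
\end{proof}

\section{Two trajectories}\label{sec:two}

Let $Y,Y'$ be any flows solving eq.~\eqref{eq:main} for $\sigma,\sigma'$, with
$\|\sigma\|_\cV,\|\sigma'\|_\cV\le K$, and let $e=\sigma-\sigma'$. Fix
$\eps\in(0,1/2)$ such that
\begin{equation}\label{eq:eps}
\|e\|_{L^q}\le\eps\quad(H>1/2),\qquad\qquad\|e\|_{W^{1,q}}\le\eps\quad(H\le1/2).
\end{equation}
The map $(x,y)\mapsto(Y_{ts}(x),Y'_{ts}(y))$ is a flow on $\TT\times\TT$ which
solves the equation with field $(\sigma(x),\sigma'(y))$. From now on $Z=(U,U')$
denotes its trajectory.

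Let $\QQ$ be the law under which $U_0$ is uniform, $U_0-U_0'$ is uniform in
$[-\eps/2,\eps/2]^d$, and these two variables and the noise are independent.
Then $d\QQ=\rho(Z_0)\,d\PP$ with
\[
\rho\le e^S,\qquad S=d\log(1/\eps).
\]
The joint law of $U$ and the noise is the same under $\QQ$ as under $\PP$, and
likewise for $U'$. So Lemma~\ref{lem:one} applies under $\QQ$ to $U$ and to
$U'$, and
\begin{equation}\label{eq:indep}
\text{under $\QQ$, each of $U_t$, $U_t'$ is uniform and independent of the noise.}
\end{equation}

For $z=(x,y)$ and $w=x-y$ put
\[
\varrho(w)=\big(\eps^2+|\iota(w)|^2\big)^{1/2},\qquad
\Xi(w)=\Big(\log\varrho(w),\frac{\iota(w)}{\varrho(w)}\Big),\qquad
F(z)=\nabla\Xi(w)\big(\sigma(x)-\sigma'(y)\big).
\]
We have $\varrho\asymp\eps+|w|$, $|\nabla\Xi|\lesssim\varrho^{-1}$ and
$|\nabla^2\Xi|\lesssim\varrho^{-2}$. Let
\[
g=1+M|\nabla\sigma|+\eps^{-1}|e|+\eps^{-1}M|\nabla e|,
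\]
where the last term is omitted if $H>1/2$, and write $\hat g(z)=g(x)+g(y)$. By
eqs.~\eqref{eq:haj} and~\eqref{eq:eps},
\begin{equation}\label{eq:Fg}
|\sigma(x)-\sigma'(y)|\lesssim\varrho(w)\hat g(z),\qquad
|F|\lesssim\hat g,\qquad\|g\|_{L^q}\lesssim1 .
\end{equation}

\begin{proposition}\label{prop:log}
Let $\varphi(z)=\log\varrho(x-y)$. Then
$\EE_\QQ\,\delta\varphi(Z)_{10}\lesssim S^{1-1/q}$.
\end{proposition}

\subsection{The case $H>1/2$}

Let $f$ be the component of $F$ which corresponds to $\varphi$. It is a bounded
function with values in $\RR^m$, and Lemma~\ref{lem:one} gives
$\|\delta f(Z)_{ts}\|_{L^q(\QQ)}\le C_\eps|t-s|^\gamma$. Let $h=1/n$ and
$t_i=ih$. We write $f_i=f(Z_{t_i})$ and $B_i=B_{t_{i+1}t_i}$, and similarly for
other functions and increments. By Lemma~\ref{lem:chain} and $\QQ\le e^S\PP$,
\[
\EE_\QQ\,\delta\varphi(Z)_{10}=\lim_{n\to\infty}\EE_\QQ\sum_{i<n}f_iB_i .
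\]
For $k\ge1$ let $f^k$ be the projection of $f$ onto the ball of radius
$M_k=S^{-H}2^{kH}$. By Lemma~\ref{lem:split},
\begin{align*}
\sum_if_iB_i={}&\sum_if_iB^0_i+\sum_{i,k}(f_i-f^k_i)B^k_i
+\sum_{i,k}f^k_iW^k_i\\
&+\sum_{i,k}f^k_{i+1}\widehat W^k_i
-\sum_{i,k}(f^k_{i+1}-f^k_i)\widehat W^k_i
\;=\;\mathrm{I}+\mathrm{II}+\mathrm{III}+\mathrm{IV}-\mathrm{V}.
\end{align*}

By eqs.~\eqref{eq:indep} and~\eqref{eq:Fg} we have
$\EE_\QQ|\mathrm I|\lesssim1$ and, since $q=1/H$,
\[
\EE_\QQ|\mathrm{II}|\lesssim\int g\sum_k2^{k(1-H)}\one_{Cg>M_k}
\lesssim\int g\,(gS^H)^{q-1}\lesssim S^{1-H}.
\]
The term $\mathrm{III}$ has mean zero under $\QQ$, because $Z_{t_i}$ is a
function of $Z_0$ and of the noise before $t_i$. Projections are
$1$-Lipschitz, so by H\"older's inequality
\[
\EE_\QQ|\mathrm V|\le C_\eps\,n\,h^{\gamma+1/2}\sum_kv_k^{1/2}\to0
\qquad\text{as }n\to\infty .
\]

It remains to estimate $\mathrm{IV}$. Under $\PP$ the point $Z_1$ is
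independent of the noise, and $Z_{t_{i+1}}$ is a function of $Z_1$ and of the
noise after $t_{i+1}$. We can therefore integrate out the Gaussian variables
$\widehat W_0,\widehat W_1,\dots$ in this order. For every $\tau>0$ we get
\[
\EE\exp\Big(\tau\,\mathrm{IV}-\frac{\tau^2}2\Gamma\Big)=1,\qquad
\Gamma=h\sum_{i,k}v_k|f^k_{i+1}|^2 .
\]
The entropy inequality $\EE_\QQ G\le\EE[\rho\log\rho]+\log\EE e^G$ then gives
\[
\EE_\QQ\mathrm{IV}\le\frac S\tau+\frac\tau2\,\EE_\QQ\Gamma .
\]
For $u\ge0$, splitting the sum at $M_k=u$ shows that
\[
\sum_k2^{k(1-2H)}\min\{u,M_k\}^2\lesssim S^{1-2H}u^q .
\]
Hence $\EE_\QQ\Gamma\lesssim S^{1-2H}$, and the choice $\tau=S^H$ yields
$\EE_\QQ\mathrm{IV}\lesssim S^{1-H}$. This proves Proposition~\ref{prop:log}
for $H>1/2$.\qed

\subsection{The case $H\le1/2$}

Apply eq.~\eqref{eq:Rphi} to the function $\Xi(x-y)$, so that
\[
\delta\Xi(U-U')_{ts}=A_{ts}+R_{ts},\qquad
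A_{ts}=\tfrac12\big(F(Z_s)+F(Z_t)\big)B_{ts}.
\]
By Lemma~\ref{lem:chain}, Proposition~\ref{prop:ent} applies to $R$. We have to
estimate the quantities $\Gamma_k$.

Call an interval $I$ of length $h$ \emph{bad} if $|\delta U_I|>h^\gamma$ or
$|\delta U'_I|>h^\gamma$. Put $D_I=1$ if $I$ is bad and
$D_I=\min\{1,|\delta\Xi(U-U')_I|\}$ otherwise. Let
\[
V_n=\sum_{I\in\cD_n}\EE_\QQ D_I^q,\qquad V=\sup_nV_n .
\]
By Lemma~\ref{lem:one} and $\gamma q>1$ we have
$\QQ(I\text{ is bad})\lesssim h$. If $I$ is not bad then
$D_I\le C_\eps h^\gamma$. Hence $V$ is finite.

Use Lemma~\ref{lem:osc} with $\ell=h^\gamma$ if $I=[s,t]$ is not bad, and
eq.~\eqref{eq:Fg} if it is. In both cases
\[
|\delta F(Z)_I|\lesssim\big(\hat g(Z_s)+\hat g(Z_t)\big)D_I
+\big(\hat G(Z_s)+\hat G(Z_t)\big)h^{\gamma(\alpha-1)},
\]
where $\|G\|_{L^2}\lesssim1$. Let $I'$ be another interval of length $h$. We
apply H\"older's inequality and eq.~\eqref{eq:indep}. Since $2<q<4$ we have
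$D_I^{2q/(q-2)}\le D_I^q$, and therefore
\[
\EE_\QQ|\delta F(Z)_I|^2|B_{I'}|^2\lesssim
h^{2H}\big(\EE_\QQ D_I^q\big)^{1-2/q}+h^{2H+2\gamma(\alpha-1)}.
\]
Now use eq.~\eqref{eq:deltaR} and sum over $I\in\cD_{k+1}$, with $h=2^{-k-1}$.
Another application of H\"older's inequality gives
\[
\Gamma_k\lesssim h^{2H-2/q}\,V^{1-2/q}+h^{2\gamma\alpha-1}.
\]
Both exponents of $h$ are positive by eq.~\eqref{eq:exps}. Thus
\begin{equation}\label{eq:Gamma}
\sum_{k\ge0}\Gamma_k^{1/2}\lesssim(1+V)^{1/2-1/q}.
\end{equation}

In the other direction,
\[
D_I^q\lesssim\one_{\{I\text{ is bad}\}}+|A_I|^q+\min\{1,|R_I|^2\},
\]
and $\EE_\QQ|A_I|^q\lesssim h^{qH}\le h$ by eqs.~\eqref{eq:indep}
and~\eqref{eq:Fg}. Summing over $I\in\cD_n$ and using eqs.~\eqref{eq:ent2}
and~\eqref{eq:Gamma}, we obtain
\[
V\lesssim1+S+(1+V)^{1-2/q}.
\]
As $V$ is finite and $S\ge\log2$, this implies $1+V\lesssim S$. Finally
$\varphi$ is the first component of $\Xi$, and eqs.~\eqref{eq:ent1}
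and~\eqref{eq:Gamma} give
\[
\EE_\QQ\,\delta\varphi(Z)_{10}\le\EE_\QQ|A_{10}|+|\EE_\QQ R_{10}|
\lesssim1+S^{1/2}S^{1/2-1/q}.
\]
This completes the proof of Proposition~\ref{prop:log}.\qed

\subsection{Stability, uniqueness and existence}

\begin{proof}[Proof of Theorem~\ref{th:main} and of Corollary~\ref{cor:transport}]
Under $\QQ$ we have $\varrho(U_0-U_0')\lesssim\eps$. By
Proposition~\ref{prop:log}, the nonnegative variable
$\log(\varrho(U_1-U_1')/\eps)$ has mean $\lesssim S^{1-1/q}$. For small $\eps$
it is larger than $cS$ on the event $|U_1-U_1'|>\sqrt\eps$. Markov's inequality
gives
\[
\EE_\QQ\big|Y_{10}(U_0)-Y'_{10}(U_0')\big|\lesssim\sqrt\eps+S^{-1/q}
\lesssim|\log\eps|^{-1/q}.
\]
The same estimate holds for the pair of flows $(Y',Y')$. By the triangle
inequality,
\[
\EE\int|Y_{10}(x)-Y'_{10}(x)|\,dx\lesssim|\log\eps|^{-1/q}
\]
for every $\eps\in(0,1/2)$ which satisfies eq.~\eqref{eq:eps}. Together with
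eq.~\eqref{eq:interp} this proves eq.~\eqref{eq:stab} for $t=1$. A general
$t\le T$ is reduced to this case by the self-similarity of $B$, which turns the
flow into one for the field $t^H\sigma$. If $\sigma=\sigma'$ we can let
$\eps\to0$, and uniqueness follows.

For existence, mollify $\sigma$. The fields $\sigma^n$ so obtained are
divergence free, bounded in $\cV$ and convergent to $\sigma$ in $L^1$. By
Example~\ref{ex:smooth} and eq.~\eqref{eq:stab}, for each $h$ their classical
flows converge in measure to a Borel map $Y^h$.

We use the following elementary fact. If measure-preserving maps $T_n$ converge
in measure to $T$, then $T$ is measure preserving and $u\circ T_n\to u\circ T$
in $L^2$ for every $u\in L^2$; this is seen by approximating $u$ with continuous
functions. If also $T_n'\to T'$ in measure, it follows that
$T_n'\circ T_n\to T'\circ T$ in measure. Applying this along almost surely
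convergent subsequences, we see that $Y$ satisfies (i)--(iii).

The uniform bound $\|\Delta_{h0}\|_{L^q}\lesssim h^{2\gamma}$ of
Lemma~\ref{lem:one} passes to the limit. It implies (iv), since $r\le q$ and
$2\gamma r>1$. It also shows that the trajectory of $Y$ satisfies
$\EE|\delta Z_{h0}|^p\le C_p(h^{pH}+h^{2\gamma q})$ for $p\ge q$, so
Kolmogorov's criterion provides a continuous modification. The corollary
follows from eq.~\eqref{eq:stab} for the reversed noise and from the elementary
fact above.
\end{proof}

\section{A counterexample}\label{sec:counter}

We now prove Theorem~\ref{th:sharp}, and $\alpha,q$ are as in that statement.
Let $k=\lfloor1/H\rfloor+1$ and write the points of $\TT$ as
$(z,x)\in\TT^k\times\TT^2$. Accordingly $B=(B',B'')\in\RR^k\times\RR^2$. The
coordinate $z$ will move as $z+B'_t$. When it approaches a Cantor set, the
coordinate $x$ is mixed down to a very small scale, at which a vanishing
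perturbation has a visible effect.

We use the following result of~\cite{ACM19}, in the form given
in~\cite[Thm.~4.1]{BD23}. For $j\ge0$ there are smooth divergence-free fields
$u_j$ and smooth functions $\vartheta_j$ on $[0,1]\times\TT^2$ such that
\begin{gather*}
\partial_t\vartheta_j+u_j\cdot\nabla\vartheta_j=0,\qquad
\vartheta_j(1,\cdot)=\vartheta_{j+1}(0,\cdot),\qquad
\|\partial_t^iu_j\|_{L^\infty C^l}\le C_{i,l}\,5^{(l-1)j}\quad(i,l\ge0),\\
\int\vartheta_j\,dx=0,\qquad\|\vartheta_j\|_{L^2}=1,\qquad
\|\vartheta_j\|_{L^\infty}\le10,\qquad\|\vartheta_j\|_{\dot H^{-1}}\le C5^{-j},
\end{gather*}
where the second line holds at every time. Let $\phi_j^t$ be the flow of $u_j$.

Choose $\kappa\in(\alpha q,1/H)$ and then $b\in(1,5)$ with
$b^\kappa>5^{\alpha q}$. Let $\cC\subset\TT^k$ be a product of $k$ self-similar
Cantor sets of dimension $1-\kappa/k$. Its $\ell$-neighborhood has volume at
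most $C\ell^\kappa$, and it carries a probability $\nu$ which gives mass at most
$C\ell^{k-\kappa}$ to balls of radius $\ell$.

\begin{lemma}\label{lem:hit}
The set $\mathcal H$ of pairs $(z,\omega)$ such that $z+B'_t\in\cC$ for some
$t\in[0,1]$ has positive measure.
\end{lemma}

\begin{proof}
The bound on $\nu$ implies $\sum_{|\xi|\le R}|\hat\nu(\xi)|^2\le CR^\kappa$. The
occupation measure $\nu'$ of $-B'$ on $[0,1]$ satisfies
\[
\EE|\hat\nu'(\xi)|^2=\int_0^1\!\!\int_0^1e^{-2\pi^2|\xi|^2|t-s|^{2H}}ds\,dt
\le C|\xi|^{-1/H}.
\]
Since $\kappa<1/H$, the convolution $\nu*\nu'$ almost surely has a density in
$L^2$. It is carried by $\cC-B'([0,1])$, which therefore has positive measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
Let $\chi_j:\TT^k\to[0,1]$ be smooth, equal to one on the closed
$b^{-j}$-neighborhood of $\cC$, supported in its $b^{-j+1}$-neighborhood, and
such that $|\nabla^l\chi_j|\le C_lb^{jl}$. Then $\chi_j=1$ on the support of
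$\chi_{j+1}$. For $a\le k$ and $i=1,2$ define
\[
\sigma^n_a=\tilde\sigma^n_a=\partial_{z_a}
+\sum_{j<n}\partial_a\chi_j(z)\,u_j(\chi_j(z),x)\cdot\nabla_x,\qquad
\sigma^n_{k+i}=0,\qquad\tilde\sigma^n_{k+i}=\chi_n(z)\,\partial_{x_i}.
\]
These fields are smooth and divergence free. They are uniformly bounded, since
at most one term of the sum is nonzero at a given $z$. The $j$-th term has
$C^l$ norm at most $C_l5^{jl}$ and a support of volume at most
$Cb^{-j\kappa}$. By interpolation its norm in $W^{\alpha,q}$ is at most
$C5^{j\alpha}b^{-j\kappa/q}$, which is summable. The same bound holds for
$\chi_j$. Hence the two sequences converge in $W^{\alpha,q}$ to the same limit.

Both flows can be computed. Put
\[
\Phi^n_z=\phi_{n-1}^{\chi_{n-1}(z)}\circ\dots\circ\phi_0^{\chi_0(z)},\qquad
\Phi^n_*=\phi^1_{n-1}\circ\dots\circ\phi^1_0,
\]
and introduce volume-preserving coordinates $(z,\hat x)$ by
$x=\Phi^n_z(\Phi^n_*)^{-1}\hat x$. Where $\nabla\chi_j\ne0$ all the later
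$\chi_{j'}$ vanish, so in these coordinates $\sigma^n_a=\partial_{z_a}$ for
$a\le k$. On the support of $\chi_n$ we have $\hat x=x$, so
$\tilde\sigma^n_{k+i}=\chi_n(z)\partial_{\hat x_i}$. Therefore
\[
Y^n_{10}(z,\hat x)=(z+B_1',\hat x),\qquad
\tilde Y^n_{10}(z,\hat x)=(z+B'_1,\hat x+\zeta_n),\qquad
\zeta_n=\int_0^1\chi_n(z+B'_t)\,dB''_t .
\]

Given $B'$, the variable $\zeta_n$ is centered Gaussian with covariance
$s_n\mathrm{Id}$ for some $s_n\ge0$. If a deterministic step function $f\ge0$
equals one on an interval of length $\tau$, its integral against a scalar
fractional Brownian motion has variance at least $c\tau^{2H}$. For $H\ge1/2$
this follows from the positivity of the covariance. For $H<1/2$ the variance is
a multiple of $\|f\|^2_{\dot H^{1/2-H}}$, which dominates $\|f\|^2_{L^{1/H}}$ by
Sobolev's inequality. The bound passes to $\zeta_n$ through the piecewise linear
approximations of $B$.

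Choose $\gamma<H$ with $b^{H/\gamma}<5$. The path $B'$ is $\gamma$-H\"older. On
$\mathcal H$ the integrand of $\zeta_n$ thus equals one on an interval of
length at least $c(\omega)b^{-n/\gamma}$, and
\begin{equation}\label{eq:var}
25^n s_n\to\infty\qquad\text{almost everywhere on }\mathcal H .
\end{equation}

Consider the function
$\Psi_n(z,x)=\vartheta_0(0,(\Phi^n_z)^{-1}x)=\vartheta_n(0,\hat x)$. For fixed
$z$, Parseval's identity gives
\[
\EE\Big[\int|\Psi_n\circ Y^n_{10}-\Psi_n\circ\tilde Y^n_{10}|^2dx\,\Big|\,B'\Big]
=2-2\sum_\xi|\hat\vartheta_n(0,\xi)|^2e^{-2\pi^2s_n|\xi|^2}
\ge2-\frac{C}{25^ns_n}.
\]
By eq.~\eqref{eq:var}, Lemma~\ref{lem:hit} and Fatou's lemma,
\begin{equation}\label{eq:lower}
\liminf_n\ \EE\int_\TT|\Psi_n\circ Y^n_{10}-\Psi_n\circ\tilde Y^n_{10}|^2>0 .
\end{equation}

Suppose that $|Y^n_{10}-\tilde Y^n_{10}|\to0$ almost everywhere along a
subsequence. The two points have the same first coordinate $z_1=z+B_1'$, which
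almost surely lies outside $\cC$. For such a $z_1$ the function
$\Psi_n(z_1,\cdot)$ is continuous and does not depend on $n$ when $n$ is large.
The integrand in eq.~\eqref{eq:lower} is bounded and would tend to zero almost
everywhere along this subsequence, a contradiction.
\end{proof}

\appendix
\section{An inequality for second differences}\label{app}

We keep the notation of Sect.~\ref{sec:two} and assume $H\le1/2$.

\begin{lemma}\label{lem:osc}
There is $G\ge0$ with $\|G\|_{L^2}\lesssim1$ for which the following holds. Let
$z=(x,y)$ and $z'=(x',y')$ have coordinates outside a fixed null set, and let
$|x-x'|,|y-y'|\le\ell\le1$. Put $w=x-y$, $w'=x'-y'$,
$D=\min\{1,|\Xi(w)-\Xi(w')|\}$ and $\hat G(z)=G(x)+G(y)$. Then
\[
|F(z)-F(z')|\lesssim\big(\hat g(z)+\hat g(z')\big)D
+\big(\hat G(z)+\hat G(z')\big)\ell^{\alpha-1}.
\]
\end{lemma}

\begin{proof}
Let $G=g+MG_0$, where
\[
G_0(x)^2=\int_{|u|\le2}
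\frac{|\nabla\sigma(x+u)-\nabla\sigma(x)|^2}{|u|^{d+2(\alpha-1)}}\,du .
\]
Then $\|G_0\|_{L^2}\lesssim\|\sigma\|_{W^{\alpha,2}}$, and
$\|G\|_{L^2}\lesssim1$.

By eq.~\eqref{eq:Fg} we may assume that $D$ is smaller than a fixed constant.
Write $\varrho=\varrho(w)$. From the definition of $\Xi$ we get
$\varrho(w')\asymp\varrho$ and $|\iota(w)-\iota(w')|\lesssim\varrho D$, hence
$|w-w'|\lesssim\varrho D$. The function $\varrho(\cdot)$ is Lipschitz, so it is
comparable to $\varrho$ on the segment from $w$ to $w'$. Therefore
$|\nabla\Xi(w)-\nabla\Xi(w')|\lesssim D/\varrho$. By eq.~\eqref{eq:Fg} it is
now enough to bound
\[
\varrho^{-1}\big|\sigma(x)-\sigma(y)-\sigma(x')+\sigma(y')\big|
+\varrho^{-1}|e(y)-e(y')| .
\]
By eq.~\eqref{eq:haj} and $\varrho\ge\eps$, the second term is
$\lesssim\ell\,(g(y)+g(y'))$, which is acceptable since $\alpha-1<1$.

Let $\sigma^\ell$ be the average of $\sigma$ over balls of radius $\ell$. For
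$|v|\le\ell$ put $k_v=\sigma-\sigma^\ell(\cdot+v)$. The Cauchy--Schwarz
inequality gives $|\nabla k_v|\lesssim\ell^{\alpha-1}G_0$. The Lebesgue points
of $k_v$ are those of $\sigma$. Apply eq.~\eqref{eq:haj} to $k_v$ with
$v=x'-x$, and to $k_0$:
\begin{align*}
\sigma(x)-\sigma(y)&=\sigma^\ell(x')-\sigma^\ell(y+v)
+O\big(\varrho\,\ell^{\alpha-1}\hat G(z)\big),\\
\sigma(x')-\sigma(y')&=\sigma^\ell(x')-\sigma^\ell(y')
+O\big(\varrho\,\ell^{\alpha-1}\hat G(z')\big).
\end{align*}
The points $y+v$ and $y'$ are at distance $|w-w'|\le2\ell$. On the ball of
radius $2\ell$ around $y'$ we have
$|\nabla\sigma^\ell|\lesssim M|\nabla\sigma|(y')$. Hence
$|\sigma^\ell(y+v)-\sigma^\ell(y')|\lesssim\varrho D\,g(y')$, and the lemma
follows.
\end{proof}

\end{document}
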